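# Universality for operator polynomials and a dichotomy for nonlocal games with noisy entanglement

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm can approximate the value of a nonlocal game when the players share unlimited perfect EPR pairs. An algorithm does exist when the pairs are depolarised. We determine which of these two behaviours occurs for every finite-dimensional bipartite state ψ. Suppose that local measurements of ψ can produce a perfectly shared bit whose two values are coherent in ψ. Then approximating the value is undecidable. In every other case, $\exp(\mathrm{poly}(\varepsilon^{-1}\log t))$ copies of ψ bring the players within ε of the optimum, where $t$ is the number of answers. This bound does not depend on the number of questions. Earlier bounds required maximally mixed marginals, grew with the number of questions, and were exponential in a power of $t$. The proof resembles the scheme of Huang, Austern and Orbanz for approximately polynomial statistics, which combines Lindeberg swapping with variance domination. As applications, we show that amplitude damping and erasure make the value computable, that partial dephasing does not, and that the corresponding interactive proofs obey explicit upper bounds.

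## 1 Introduction

In a nonlocal game $G$, a referee draws questions $(x,y)$ from a known distribution and sends them to two players who cannot communicate. The players return answers $a,b\in[t]$ and win with a probability $V(x,y,a,b)\in[0,1]$. Let $\omega_n(G,\psi)$ be their best winning probability when they share $n$ copies of a bipartite state ψ, and let $\omega(G,\psi)=\sup_n\omega_n(G,\psi)$. We are interested in approximations of the form

$$\omega_D(G,\psi)\;\approx\;\omega(G,\psi)\qquad\text{for a number of copies $D$ known in advance.}\tag{1}$$

Whenever (1) holds, the value can be approximated by a finite search.

For a perfect EPR pair, the theorem MIP\* = RE [12] rules out any computable choice of $D$. Qin and Yao [18] showed that (1) holds for *noisy maximally entangled states*. These have maximally mixed marginals and maximal correlation below one. The two results leave out most states, including an EPR pair that has undergone amplitude damping, erasure or dephasing. To our knowledge, the following question has remained open:

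<p align="center"><em>For which shared states can the value of a game be approximated?</em></p>

Our approach has a parallel in a paper on statistics. Huang, Austern and Orbanz [11] study approximately polynomial functions of independent random vectors in two steps. They first replace the inputs of a multilinear polynomial by surrogates with the same first two moments, at a cost given by the third powers of the influences. They then use *variance domination* to pass to any statistic that is close to such a polynomial in norm.

A measurement on $\psi^{\otimes n}$ is also a function of $n$ independent inputs, but Gaussian surrogates are not available for it. If a marginal σ of ψ is not maximally mixed, then some observables satisfy $\operatorname{tr}\sigma XY\neq\operatorname{tr}\sigma YX$. No commuting variables have these second moments. We therefore use randomly signed copies of the state itself as surrogates. We also work with the Kraus operators of a measurement instead of its effects. Positivity is then automatic, and every quantity to be compared is a polynomial of degree four in these operators.

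Call a pair of local projections $(\Pi,\Pi')$ a **common bit** of ψ if

$$(\Pi\otimes I)\psi=(I\otimes\Pi')\psi\qquad\text{and}\qquad 0<\operatorname{tr}\psi(\Pi\otimes I)<1 .$$

Call it **coherent** if $\Pi\otimes I$ does not commute with ψ. We prove three main results:

1. A universality theorem for multilinear operator polynomials over an arbitrary state (Theorem 1), with an extension to measurements (Theorem 2 and Proposition 3).
2. An explicit form of (1) for every state without a common bit (Theorem 4 and Lemma 5).
3. Undecidability for every state with a coherent common bit (Theorem 6).

They have the following consequences.

- **A complete classification.** A computable bound in (1) exists if and only if ψ has no coherent common bit (Section 3.1).
- **Dependence on the game.** The number of copies is independent of the number of questions and quasi-polynomial in the number of answers. Both features are new even for depolarised EPR pairs.
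- **The type of noise matters.** Any amount of amplitude damping or erasure makes the value computable. No amount of dephasing short of complete dephasing does so (Section 3.2).
- **Interactive proofs.** Provers restricted to a state without a coherent common bit can prove only statements in nondeterministic doubly exponential time. With short answers they can prove only statements in NEXP (Section 3.3).

### 1.1 Related work

*Games with noisy entanglement.* The closest results are those of Qin and Yao [18, 19] and of Dong, Fu, Natarajan, Qin, Xu and Yao [4]. All concern noisy maximally entangled states, and all use a matrix invariance principle with commuting surrogates. The best bound on $D$ known to us is that of [4]. It is polynomial in the number of questions and exponential in a power of $t/\varepsilon$. The same paper identifies the resulting proof systems with NEXP when answers have constant length.

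*Non-interactive simulation.* For classical sources, bounds of the form (1) are due to Ghazi, Kamath and Sudan [9], De, Mossel and Neeman [2], and Ghazi, Kamath and Raghavendra [8]. From these papers and [18] we take the overall plan: smooth the strategies, set aside the influential coordinates, and compress the rest at random. The link between maximal correlation and common bits goes back to Witsenhausen [20]. Quantum maximal correlation was introduced by Beigi [1], and we use a symmetrically weighted variant of it.

*Lindeberg's principle.* Invariance for multilinear polynomials with small influences is due to Mossel, O'Donnell and Oleszkiewicz [16]. A treatment of vector inputs and approximate polynomials is given in [11]. Hashing coordinates into buckets is standard in derandomisation [14] and is also used in [4].

*Other borrowed tools.* We use Kosaki's weighted $L_p$ norms [13] and the Powers–Størmer argument [17]. The comparison of entropy production with a Dirichlet form is familiar from logarithmic Sobolev inequalities. Our low-degree approximation uses the holomorphic semigroup method, as in Mendel and Naor [15]. Lemma A.1 is a case of Finner's inequality [7], and the random threshold in Appendix D is in the spirit of correlated sampling [3]. Appendix F uses von Neumann's unbiasing trick, the Hamming code, and the separation into key and shield from the theory of private states [10].

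## 2 Main results

Throughout, ψ is a density matrix on $\mathbb C^m\otimes\mathbb C^{m'}$. After restricting to supports, its marginals $\sigma_A,\sigma_B$ are invertible, and we let α be the smallest of their eigenvalues. When one player is under discussion, σ denotes that player's marginal and $\boldsymbol\sigma=\sigma^{\otimes n}$. The $n$ tensor factors are called *sites*. We write $\|\cdot\|_p$ for unnormalised Schatten norms and $C$ for absolute constants, and we assume $t\ge2$.

A *column* $K=(K_a)_{a\le t}$ consists of operators on one player's $n$ sites, stacked into one matrix. It is a *measurement* if $K^*K=\sum_aK_a^*K_a=I$. For columns $K$ and $L$ of the two players, define the array

$$\mathsf p(K,L)=\Big(\operatorname{tr}\psi^{\otimes n}(K_a^*K_a\otimes L_b^*L_b)\Big)_{a,b\le t}.$$

For measurements, this is the joint law of the answers. We measure arrays in the entrywise $\ell_1$ norm $|\cdot|_1$. For a column $K$ and an operator $A$, put

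$$\|K\|_{(2)}=\|K\boldsymbol\sigma^{1/2}\|_2,\qquad \|K\|_{(4)}=\|K\boldsymbol\sigma^{1/4}\|_4,\qquad [A]=\|\boldsymbol\sigma^{1/4}A\boldsymbol\sigma^{1/4}\|_2 .$$

For a random column, let $N_4(K)=(\mathbb E\|K\|_{(4)}^4)^{1/4}$.

Let $\mathcal E_iA=I_i\otimes\operatorname{tr}_i(\sigma_iA)$ be the average over site $i$, and let $\mathcal E_M=\prod_{i\in M}\mathcal E_i$. These maps are unital and completely positive. They are commuting orthogonal projections for both $\|\cdot\|_{(2)}$ and $[\cdot]$, and they act on columns entry by entry. They give the Hoeffding decomposition

$$K=\sum_{S\subseteq[n]}K_S,\qquad K_S=\prod_{i\in S}(1-\mathcal E_i)\prod_{i\notin S}\mathcal E_i\,K .$$

The *degree* of $K$ is the largest $|S|$ with $K_S\ne0$. The *influence* of site $i$ is

$$\operatorname{Inf}_i(K)=\|K-\mathcal E_iK\|_{(2)}^2=\sum_{S\ni i}\|K_S\|_{(2)}^2 .$$

### 2.1 Universality of multilinear operator polynomials

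Fix a set $H\subseteq[n]$ and an integer $D$. Draw independent uniform signs $s_1,\dots,s_n$ and, independently of them, a uniform map $h:[n]\to[D]$. For a column $P$ on $n$ sites, define a random column on $D$ sites by

$$\Theta_HP=\sum_{S:\ h\text{ is injective on }S}\Big(\prod_{i\in S\setminus H}s_i\Big)\,h_*P_S .$$

Here $h_*$ moves the tensor factor at site $i$ to site $h(i)$. Both players use the same $s$ and $h$.

**Theorem 1 (Universality for operator polynomials).** *Let ψ be any state. Let $P$ and $Q$ be columns of the two players, of degree at most $d\ge1$, with $\|P\|_{(2)},\|Q\|_{(2)}\le1$. Suppose that $\operatorname{Inf}_i(P),\operatorname{Inf}_i(Q)\le\tau$ for all $i\notin H$. Put*

$$\Delta=\Big(\frac8\alpha\Big)^{2d}\Big(8d\sqrt\tau+\frac{16d^2(1+|H|)^{2d}}{D}\Big).$$

*Then*

$$\big|\mathbb E\,\mathsf p(\Theta_HP,\Theta_HQ)-\mathsf p(P,Q)\big|_1\le\Delta .\tag{2}$$

*Moreover,*

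$$N_4(\Theta_HP)^4\le\|P\|_{(4)}^4+\Delta,\qquad \mathbb E\big[(\Theta_HP)^*(\Theta_HP)-I\big]^2\le[P^*P-I]^2+3\Delta .\tag{3}$$

The first term of Δ comes from Lindeberg swapping, and the second from collisions of $h$. Neither depends on $n$ or $t$.

**Example 1 (An average).** Let $X$ be a one-site operator with $\operatorname{tr}\sigma X=0$ and $\|X\|_{(2)}=1$. Let $P=n^{-1/2}\sum_iX_i$ and $H=\emptyset$. Then

$$\Theta_HP=\sum_{j\le D}c_jX_j,\qquad c_j=n^{-1/2}\sum_{i:\,h(i)=j}s_i,$$

and Δ is of order $\alpha^{-2}(n^{-1/2}+D^{-1})$. An average over $n$ copies has been replaced by a randomly weighted average over $D$ copies.

### 2.2 Approximately polynomial measurements

Measurements need not have low degree, and $\Theta_H$ need not map measurements to measurements. The next result handles both issues. Its first part is our form of variance domination. It uses a fourth-moment norm because both players' operators are perturbed at once.

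**Theorem 2 (Variance domination and rounding).**

(i) *Let $K,L$ be random measurements, and let $K',L'$ be random columns with $N_4(K-K'),\,N_4(L-L')\le\delta\le1$. Then $\mathbb E|\mathsf p(K,L)-\mathsf p(K',L')|_1\le15\delta$.*

(ii) *For every column $P$ there is a measurement $W$ with $\|W-P\|_{(4)}^2\le[P^*P-I]$.*

So far ψ has been arbitrary. Noise enters through the *maximal correlation*

$$\rho(\psi)=\sup\big\{|\operatorname{tr}\psi(A\otimes B)|:\ \operatorname{tr}\sigma_AA=\operatorname{tr}\sigma_BB=0,\ \ [A],[B]\le1\big\}.$$

Lemma B.1 shows that $\rho\le1$. For maximally mixed marginals, ρ is the quantity used in [4, 18].

**Proposition 3 (Measurements are approximately polynomial).** *Suppose $\rho<1$. Fix $\eta\in(0,1/2)$ and put $\lambda=\log(2t)/(\eta(1-\rho))$. There are numbers $\mathcal I,d\in[1,\lambda^C]$ with the following property. For every $n$, each measurement $K^\circ$ of either player can be assigned a measurement $K$ and a column $P$ such that:*

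(i) $\sum_i\operatorname{Inf}_i(K)\le\mathcal I$;

(ii) *$P=\sum_{|S|\le d}\mu_{|S|}K_S$ for some $\mu_j\in[0,1]$, and $\|K-P\|_{(4)}\le\eta$;*

(iii) *if $K$ and $L$ are assigned to measurements $K^\circ$ and $L^\circ$ of the two players, then $|\mathsf p(K,L)-\mathsf p(K^\circ,L^\circ)|_1\le20\eta$.*

The number of answers enters only through $\log t$, which bounds the information that an answer can carry about the state.

### 2.3 A bound on the number of copies and its dependence on the game

**Theorem 4 (Bounded number of copies).** *Suppose $\rho(\psi)<1$, and let $\varepsilon\in(0,1)$. There is an integer $D$ with*

$$\log D\;\le\;\Big(\frac{\log 2t}{\varepsilon(1-\rho)}\Big)^{C}\log\frac2\alpha$$

*for which the following holds. For every $n$ and all finite families of measurements $(K^x)$ and $(L^y)$ on $n$ copies, there are jointly distributed random measurements $(\hat K^x)$ and $(\hat L^y)$ on $D$ copies such that*

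$$\big|\mathbb E\,\mathsf p(\hat K^x,\hat L^y)-\mathsf p(K^x,L^y)\big|_1\le\varepsilon\qquad\text{for all }x,y .$$

*In particular, $\omega_D(G,\psi)\ge\omega(G,\psi)-\varepsilon$ for every game $G$ with $t$ answers.*

The last assertion needs no shared randomness, since some realisation of the random measurements wins at least as often as their average.

The natural way to apply Theorem 1 is to let $H$ contain every site that is influential for some question. This would make $D$ grow with the number of questions. Instead, each player protects only the sites that are influential for the question received. The two players may then disagree on $H$. A shared random threshold makes the disagreement small in norm, and variance domination absorbs it.

The hypothesis of Theorem 4 has an operational meaning.

**Lemma 5.** *We have $\rho(\psi)<1$ if and only if ψ has no common bit.*

**Remark 1.** The exponent $C$ is large and has not been optimised. We do not know whether $D$ can be taken polynomial in $1/\varepsilon$.

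### 2.4 A matching undecidability result

**Theorem 6 (Undecidability).** *Suppose ψ has a coherent common bit. Then there is a constant $\beta>0$ such that no algorithm, given a game $G$, distinguishes $\omega(G,\psi)\ge\beta^2$ from $\omega(G,\psi)\le\beta^2/4$.*

The proof first extracts dephased EPR pairs from ψ. It then tiles the hypercube with sets of diameter two. Inside one tile, any two basis states differ at only two sites, so the coherence between them does not decay as the tile grows. The players thus obtain maximally entangled states of unbounded dimension with fidelity bounded away from zero, and [12] applies.

## 3 Applications

### 3.1 Necessary and sufficient condition for a bounded number of copies

Theorems 4 and 6 leave the states that have common bits, none of them coherent. Such bits amount to classical shared randomness, and these states reduce to Theorem 4.

**Corollary 7 (Dichotomy).** *Let ψ be a finite-dimensional bipartite state.*

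(i) *If ψ has no coherent common bit, there is a constant $C_\psi$ such that $\omega_D(G,\psi)\ge\omega(G,\psi)-\varepsilon$ for every game with $t$ answers, every $\varepsilon\in(0,1)$, and every $D\ge\exp\big((\varepsilon^{-1}\log2t)^{C_\psi}\big)$.*

(ii) *If ψ has a coherent common bit, then approximating $\omega(G,\psi)$ to within a certain constant is undecidable.*

When the entries of ψ are computable, $\omega_D(G,\psi)$ can be approximated by exhaustive search. The value is therefore computable exactly in case (i), and in case (ii) no computable bound on $D$ exists.

### 3.2 Standard noise models

Let Φ be an EPR pair, and let $0<q<1$.

**Example 2 (States of full rank).** If ψ is invertible, a common bit satisfies $\Pi\otimes I=I\otimes\Pi'$. Both projections are then scalars, which the definition excludes. Theorem 4 thus applies to any state after any amount of global depolarising noise, whatever its marginals.

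**Example 3 (Amplitude damping).** Damp the first half of Φ with probability $q$. The resulting state has support spanned by $|01\rangle$ and $|00\rangle+\sqrt{1-q}\,|11\rangle$. Up to complements, the first vector forces a common bit to be $\Pi=|0\rangle\langle0|$, $\Pi'=|1\rangle\langle1|$. This pair fails on the second vector, so Theorem 4 applies.

**Example 4 (Erasure).** Let $\psi=(1-q)\Phi+q\,|e\rangle\langle e|\otimes I/2$, where $|e\rangle$ flags an erasure. The support contains $|e\rangle\otimes v$ for every $v$, which forces $\Pi'$ to be a scalar. Theorem 4 applies again.

**Example 5 (Dephasing).** For $0<\beta\le1$, let

$$\psi_\beta=\tfrac12\big(|00\rangle\langle00|+|11\rangle\langle11|\big)+\tfrac\beta2\big(|00\rangle\langle11|+|11\rangle\langle00|\big).\tag{4}$$

The standard basis gives a coherent common bit. The value is therefore uncomputable, however small β is.

### 3.3 Interactive proofs with noisy entanglement

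**Corollary 8.** *Let ψ have algebraic entries and no coherent common bit.*

(i) *Fix $t$, $c$ and $\varepsilon>0$. For games given by their tables, distinguishing $\omega(G,\psi)\ge c$ from $\omega(G,\psi)\le c-\varepsilon$ is in NP.*

(ii) *Consider two-prover, one-round protocols with a constant gap, in which the provers share copies of ψ. On inputs of length $N$, they decide only languages in $\mathrm{NTIME}(2^{2^{\mathrm{poly}(N)}})$. For some $c_\psi>0$, they decide only languages in NEXP if the answers have at most $(\log N)^{c_\psi}$ bits.*

*Proof.* Take $D$ from Corollary 7, with error a quarter of the gap. A witness lists a rational approximation of one measurement on $D$ copies for each question. The verifier checks that each matrix is close to an isometry and evaluates the winning probability. This takes time polynomial in the size of the game and in $(mm')^D$. In (i), $D$ is constant. In (ii), the game has size $2^{\mathrm{poly}(N)}$ and $D\le2^{\mathrm{poly}(N)}$. Under the bound on the answer length, $D\le N$ for large $N$. ∎

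We do not know whether the doubly exponential bound in (ii) can be lowered to NEXP.

# Appendices

- Appendix A proves Theorem 1.
- Appendix B collects norm inequalities and proves Theorem 2.
- Appendix C proves Proposition 3.
- Appendix D combines these results to prove Theorem 4.
- Appendix E proves Lemma 5 and Corollary 7.
- Appendix F proves Theorem 6.

## A Proof of Theorem 1: Universality

Let $\mathbf S=(S_1,\dots,S_4)$ be a quadruple of subsets of $[n]$, each of size at most $d$. We say that a site is *covered $k$ times* if it lies in exactly $k$ of the four sets.

**Lemma A.1.** *Let $f_1,\dots,f_4$ be nonnegative functions on such subsets. Then*

$$\sum_{\mathbf S}\prod_{r=1}^4f_r(S_r)\le\big(8(1+|H|)\big)^{2d}\prod_{r=1}^4\|f_r\|_{\ell_2},$$

*where the sum runs over the quadruples in which every site covered once lies in $H$.*

*Proof.* For nonempty $J\subseteq[4]$, let $U_J$ be the set of sites that lie in $S_r$ exactly when $r\in J$. Each $S_r$ is the disjoint union of the eight sets $U_J$ with $r\in J$. View $f_r(S_r)$ as a function of these eight sets, equal to zero unless they are disjoint. Its $\ell_2$ norm is then at most $8^{d/2}\|f_r\|_{\ell_2}$.

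Now sum over the variables $U_J$ one at a time. Each $U_{\{r\}}$ takes at most $(1+|H|)^d$ values, so Cauchy–Schwarz costs a factor $(1+|H|)^{d/2}$. For $|J|\ge2$, use $\sum_U\prod_{r\in J}g_r(U)\le\prod_{r\in J}\|g_r\|_{\ell_2}$, which costs nothing. ∎

*Proof of Theorem 1.* Expand $\mathsf p(P,Q)=\sum_{\mathbf S}\mathsf c(\mathbf S)$, where

$$\mathsf c(\mathbf S)_{ab}=\operatorname{tr}\psi^{\otimes n}\big(P_{a,S_1}^*P_{a,S_2}\otimes Q_{b,S_3}^*Q_{b,S_4}\big).$$

We need two facts about these terms.

First, $\mathsf c(\mathbf S)=0$ if some site is covered once. Indeed, tracing out that copy of ψ applies $\mathcal E_i$ to the one factor acting there, and this gives zero.

Second, an operator $Z$ acting on at most $d$ sites satisfies $\|Z\|_\infty\le\alpha^{-d/2}\|Z\|_{(2)}$. Cauchy–Schwarz over $a$ and over $b$ then gives

$$|\mathsf c(\mathbf S)|_1\le w(\mathbf S):=\alpha^{-2d}\,\|P_{S_1}\|_{(2)}\|P_{S_2}\|_{(2)}\|Q_{S_3}\|_{(2)}\|Q_{S_4}\|_{(2)} .\tag{5}$$

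This argument uses only the operator norms of the four factors. Hence (5) also holds after the factors are moved to other sites, whether or not they then overlap.

**Swapping.** Go through the sites $i\notin H$ one at a time. At site $i$, multiply every component $P_S$ and $Q_S$ with $i\in S$ by $s_i$, and average over $s_i$. A term is unchanged if $i$ is covered zero, two or four times. It already vanishes if $i$ is covered once. So the swap only deletes terms in which $i$ is covered three times.

Put $M_i^2=\max\{\operatorname{Inf}_i(P),\operatorname{Inf}_i(Q)\}$. There are four choices of the three sets that contain $i$. For each choice, apply (5) and Lemma A.1 with the empty set in place of $H$. The swap then changes the array by at most $4(8/\alpha)^{2d}M_i^3$. Since $\sum_iM_i^2\le2d$, all the swaps together cost at most

$$4(8/\alpha)^{2d}\sum_{i\notin H}M_i^3\le(8/\alpha)^{2d}\,8d\sqrt\tau .$$

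What remains is $\sum_{\mathbf S\text{ even}}\mathsf c(\mathbf S)$. Here *even* means that every site outside $H$ is covered an even number of times.

**Hashing.** Expand $\mathbb E\,\mathsf p(\Theta_HP,\Theta_HQ)$ in the same way. Averaging over the signs leaves exactly the even quadruples. If $h$ is injective on $S_1\cup\dots\cup S_4$, the term of $\mathbf S$ equals $\mathsf c(\mathbf S)$. This fails with probability at most $\binom{4d}2/D\le8d^2/D$. When it fails, the two terms differ by at most $2w(\mathbf S)$. By Lemma A.1, the total difference is at most

$$\frac{16d^2}{D}\Big(\frac8\alpha\Big)^{2d}(1+|H|)^{2d}.$$

This proves (2).

**The norm bounds.** Diagonalise σ with eigenvalues $\lambda_k$, and let $\psi_0$ be the pure state $\sum_k\sqrt{\lambda_k}\,|kk\rangle$. Both of its marginals equal σ. With a bar denoting entrywise conjugation, we have $\operatorname{tr}\psi_0^{\otimes n}(A\otimes\bar A)=[A]^2$.

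Conjugation commutes with $\Theta_H$ and preserves degrees, norms and influences. Apply (2) to $\psi_0$ with $Q=\bar P$, and sum over $a,b$. This shows that $\Theta_H$ changes $[P^*P]^2=\|P\|_{(4)}^4$ by at most Δ in expectation. Taking $Q=(I,0,\dots,0)$ shows the same for $\operatorname{tr}\boldsymbol\sigma P^*P$. Both bounds in (3) follow, because

$$[P^*P-I]^2=[P^*P]^2-2\operatorname{tr}\boldsymbol\sigma P^*P+1 .\qquad∎$$

## B Proof of Theorem 2: Variance domination

**Lemma B.1.**

(i) *For Hermitian $A$, we have $[A]^2\le\operatorname{tr}\boldsymbol\sigma A^2$. For a column $K$, we have $\|K\|_{(4)}^4\le\|K\|_\infty^2\|K\|_{(2)}^2$.*

(ii) *We have $[K^*K']\le\|K\|_{(4)}\|K'\|_{(4)}$, with equality when $K=K'$.*

(iii) *We have $\|\mathcal E_MK\|_{(4)}\le\|K\|_{(4)}$.*

(iv) *We have $|\operatorname{tr}\psi^{\otimes n}(A\otimes B)|\le[A][B]$.*

*Proof.* Part (ii) is Hölder's inequality for Schatten norms.

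For (i), Cauchy–Schwarz gives $[A]^2=\operatorname{tr}(\boldsymbol\sigma^{1/2}A\boldsymbol\sigma^{1/2}A)\le\operatorname{tr}\boldsymbol\sigma A^2$. Now take $A=K^*K$ and use $A^2\le\|K\|_\infty^2A$.

For (iii), the Kadison–Schwarz inequality gives $(\mathcal E_MK)^*(\mathcal E_MK)\le\mathcal E_M(K^*K)$. The norm $[\cdot]$ is monotone on positive operators, and $\mathcal E_M$ does not increase it.

For (iv), it suffices to take $n=1$, since $\psi^{\otimes n}$ is itself a state. Put $X=\sigma_A^{1/4}A\sigma_A^{1/4}$ and $Y=\sigma_B^{1/4}B\sigma_B^{1/4}$. On the strip $0\le\operatorname{Re}\zeta\le1$, consider the bounded analytic function

$$g(\zeta)=\operatorname{tr}\psi\Big(\sigma_A^{-\zeta/2}X\sigma_A^{(\zeta-1)/2}\otimes\sigma_B^{(\zeta-1)/2}Y\sigma_B^{-\zeta/2}\Big).$$

For any $A'$ and $B'$, Cauchy–Schwarz bounds $|\operatorname{tr}\psi(A'\otimes B')|$ by both

$$\|A'\sigma_A^{1/2}\|_2\,\|\sigma_B^{1/2}B'\|_2\qquad\text{and}\qquad\|\sigma_A^{1/2}A'\|_2\,\|B'\sigma_B^{1/2}\|_2 .$$

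The first bound gives $|g|\le\|X\|_2\|Y\|_2$ on $\operatorname{Re}\zeta=0$, and the second gives the same on $\operatorname{Re}\zeta=1$. The three-lines theorem at $\zeta=1/2$ gives (iv). ∎

*Proof of Theorem 2.* (i) Define the bilinear map

$$\xi(K,L)=\big((K_a\otimes L_b)(\psi^{\otimes n})^{1/2}\big)_{a,b},$$

so that $\mathsf p(K,L)_{ab}=\|\xi(K,L)_{ab}\|_2^2$. Lemma B.1(ii) and (iv) give $\|\xi(K,L)\|_2\le\|K\|_{(4)}\|L\|_{(4)}$. For random columns it follows that $(\mathbb E\|\xi(K,L)\|_2^2)^{1/2}\le N_4(K)N_4(L)$.

Write $\xi=\xi(K,L)$ and $\xi'=\xi(K',L')$. Cauchy–Schwarz gives

$$|\mathsf p(K,L)-\mathsf p(K',L')|_1\le(\|\xi\|_2+\|\xi'\|_2)\,\|\xi-\xi'\|_2 .$$

Measurements have $N_4=1$, so $N_4(K'),N_4(L')\le2$. Also $\xi-\xi'=\xi(K-K',L)+\xi(K',L-L')$. The expectation is therefore at most $(1+4)(\delta+2\delta)=15\delta$.

(ii) Take a polar decomposition $P\boldsymbol\sigma^{1/4}=WX$, with $W$ an isometry and $X\ge0$. Put $Y=\boldsymbol\sigma^{1/4}$. Then

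$$\|P-W\|_{(4)}=\|X-Y\|_4\qquad\text{and}\qquad[P^*P-I]=\|X^2-Y^2\|_2 .$$

Let $(e_j)$ be an orthonormal eigenbasis of $X-Y$, with eigenvalues $\kappa_j$. Then

$$|\langle e_j,(X^2-Y^2)e_j\rangle|=|\kappa_j|\,\langle e_j,(X+Y)e_j\rangle\ge\kappa_j^2 .$$

Squaring and summing over $j$ gives $\|X^2-Y^2\|_2^2\ge\|X-Y\|_4^4$. ∎

## C Proof of Proposition 3: Polynomial approximation

For $z\in\mathbb C$, let

$$T_zK=\sum_Sz^{|S|}K_S=\prod_i\big(z+(1-z)\mathcal E_i\big)K .$$

For $z\in[0,1]$, this map is unital and completely positive. For $|z|\le1$, it is a contraction in $\|\cdot\|_{(2)}$. Set

$$J=\Big\lceil\frac1{1-\rho}\log\frac t{\eta(1-\rho)}\Big\rceil,\qquad\gamma=\frac\eta{J^2},\qquad\mathcal I=\frac{\log2t}\gamma .$$

Write $A_a=(K_a^\circ)^*K_a^\circ$ and $B_b=(L_b^\circ)^*L_b^\circ$. We will construct $K$ so that $K_a^*K_a=T_{e^{-u}}A_a$ for some $u\in(0,\gamma]$ that depends only on $K^\circ$.

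### C.1 Smoothing barely changes the answers

Fix weights $v_{ab}\in[0,1]$, and consider the polynomial

$$f(z)=\sum_{a,b}v_{ab}\operatorname{tr}\psi^{\otimes n}(T_zA_a\otimes B_b)=\sum_jc_jz^j .$$

It takes values in $[0,1]$ for $z\in[0,1]$.

Components $A_{a,S}$ and $B_{b,S'}$ with $S\ne S'$ pair to zero. When $S=S'$, the pairing is a tensor power of a bilinear form of norm ρ, so it is at most $\rho^{|S|}[A_{a,S}][B_{b,S}]$ in modulus. By Lemma B.1(i), $\sum_a[A_a]^2\le1$, and likewise for $B$. Hence

$$|c_j|\le\rho^j\sum_{a,b}[A_a][B_b]\le t\rho^j .$$

The terms with $j>J$ therefore contribute at most η on $[0,1]$. The other terms form a polynomial of degree at most $J$ that is bounded by $2$ on $[0,1]$. By Markov's inequality for polynomials, its derivative is at most $4J^2$ there.

If the two players smooth for times $u,u'\le\gamma$, the weighted sum becomes $f(e^{-u-u'})$, and

$$|f(e^{-u-u'})-f(1)|\le2\eta+8J^2\gamma=10\eta .$$

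Taking the supremum over the weights proves (iii).

### C.2 Smoothing bounds the total influence

Ignore the answers with $A_a=0$. For $u>0$, the matrices

$$\varrho_a(u)=\boldsymbol\sigma^{1/2}\,(T_{e^{-u}}A_a)\,\boldsymbol\sigma^{1/2}$$

are positive definite and sum to $\boldsymbol\sigma$. Their traces $p_a$ do not depend on $u$. With $\mathcal R_i\varrho=\sigma_i\otimes\operatorname{tr}_i\varrho$, they satisfy

$$\varrho_a'=-\sum_i(\varrho_a-\mathcal R_i\varrho_a).$$

Consider

$$F(u)=\sum_a\operatorname{tr}\varrho_a(\log\varrho_a-\log\boldsymbol\sigma).$$

Operator monotonicity of the logarithm gives $F\le0$. Nonnegativity of relative entropy gives $F\ge\sum_ap_a\log p_a\ge-\log t$. By the mean value theorem, some $u\in[\gamma/2,\gamma]$ satisfies $-F'(u)\le2\gamma^{-1}\log t$. Fix this $u$.

The operator $\log\mathcal R_i\varrho_a-\log\boldsymbol\sigma$ acts as the identity on site $i$, and $\operatorname{tr}_i(\varrho_a-\mathcal R_i\varrho_a)=0$. Therefore

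$$-F'(u)=\sum_{a,i}\operatorname{tr}(\varrho_a-\mathcal R_i\varrho_a)(\log\varrho_a-\log\mathcal R_i\varrho_a)\ \ge\ 4\sum_{a,i}\big\|\varrho_a^{1/2}-(\mathcal R_i\varrho_a)^{1/2}\big\|_2^2 .$$

For the inequality, expand both sides in the eigenbases of the two matrices and use $(p-q)(\log p-\log q)\ge4(\sqrt p-\sqrt q)^2$.

Define $K_a=\varrho_a^{1/2}\boldsymbol\sigma^{-1/2}$. Then $K_a^*K_a=T_{e^{-u}}A_a$, so $K$ is a measurement. The operator $(\mathcal R_i\varrho_a)^{1/2}\boldsymbol\sigma^{-1/2}$ acts as the identity on site $i$, and $\mathcal E_i$ is the orthogonal projection onto such operators. Hence

$$\operatorname{Inf}_i(K)\le\sum_a\big\|\varrho_a^{1/2}-(\mathcal R_i\varrho_a)^{1/2}\big\|_2^2 .$$

Summing over $i$ proves (i).

### C.3 Approximation in the fourth-moment norm

**A bound for complex $z$.** We claim that $\|T_zK\|_{(4)}\le1$ on the set

$$\Omega=\{0\}\cup\{z\ne0:\ |\arg z|\le\log(1/|z|)\},\qquad\arg z\in(-\pi,\pi].$$

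Fix $r\ge0$ and $|\theta|\le\pi/2$. On the strip $0\le\operatorname{Re}\zeta\le1$, put

$$z(\zeta)=\exp(-re^{i\theta\zeta}),\qquad\Gamma(\zeta)=(T_{z(\zeta)}K)\,\boldsymbol\sigma^{\zeta/2}.$$

We have $|z(\zeta)|\le1$ throughout, so Γ is bounded and analytic. On $\operatorname{Re}\zeta=0$, we have $z(\zeta)\in(0,1]$, and so $\|\Gamma\|_\infty\le1$. On $\operatorname{Re}\zeta=1$, we have $\|\Gamma\|_2\le1$. Complex interpolation of Schatten norms gives $\|\Gamma(1/2)\|_4\le1$. The points $z(1/2)$ fill $\Omega\setminus\{0\}$, and $z=0$ follows by continuity. This proves the claim.

**A map into Ω.** Let $\phi(w)=1-(1-w)^{1/100}$. We check that φ maps the open unit disc into Ω. Write $z=\phi(w)=1-Re^{i\vartheta}$, where $R\le1.007$ and $|\vartheta|\le0.0158$. Then $\operatorname{Re}z\ge-0.007$ and $|\operatorname{Im}z|\le0.016$.

If $|z|\le e^{-\pi}$, then $z\in\Omega$. Otherwise, the two bounds above force $\operatorname{Re}z\ge0.04$, and so $|\arg z|\le0.4R$. On the other hand,

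$$\log\frac1{|z|}\ge\frac{1-|z|^2}2=\frac{R(2\cos\vartheta-R)}2\ge0.49R .$$

So $z\in\Omega$ in this case too.

**Truncation.** Expand $T_{\phi(w)}K=\sum_kK^{(k)}w^k$. Cauchy's estimate gives $\|K^{(k)}\|_{(4)}\le1$. Since $\phi(0)=0$, the column $K^{(k)}$ has degree at most $k$. Put

$$\kappa=\frac{\eta^4}{64\,\mathcal I},\qquad w_0=1-\kappa^{100},\qquad d=\Big\lceil\kappa^{-100}\log\frac{2}{\eta\,\kappa^{100}}\Big\rceil,\qquad P=\sum_{k\le d}K^{(k)}w_0^k .$$

Then $\phi(w_0)=1-\kappa$, and

$$\|T_{1-\kappa}K-P\|_{(4)}\le\frac{w_0^{d+1}}{1-w_0}\le\frac\eta2 .$$

Next, $(1-(1-\kappa)^j)^2\le\kappa j$ gives $\|K-T_{1-\kappa}K\|_{(2)}^2\le\kappa\mathcal I$. The operator norm of $K-T_{1-\kappa}K$ is at most $2$. By Lemma B.1(i),

$$\|K-T_{1-\kappa}K\|_{(4)}^4\le4\kappa\mathcal I=(\eta/2)^4 .$$

Thus $\|K-P\|_{(4)}\le\eta$.

Finally, the Taylor coefficients of φ are nonnegative. The multiplier of $K_S$ in $P$ is therefore a partial sum of a nonnegative series with total $\phi(w_0)^{|S|}\le1$, and it vanishes when $|S|>d$. This proves (ii). Both $\mathcal I$ and $d$ are at most $\lambda^C$. ∎

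## D Proof of Theorem 4: Bounded number of copies

**Parameters.** Put $\eta=(\varepsilon/141)^2$, and take $\mathcal I$ and $d$ from Proposition 3. Define

$$\ell=\frac{4\mathcal I}{\eta^4},\qquad\sqrt{\tau_0}=\frac{\eta^4}{16d}\Big(\frac\alpha8\Big)^{2d},\qquad k_0=\frac{2\mathcal Ie^\ell}{\tau_0},\qquad D=\Big\lceil\frac{32d^2}{\eta^4}\Big(\frac{8(1+k_0)}\alpha\Big)^{2d}\Big\rceil .$$

Then $\log D$ obeys the stated bound. In Theorem 1, we have $\Delta\le\eta^4$ whenever $\tau\le\tau_0$ and $|H|\le k_0$.

**The new strategy.** Apply Proposition 3 to each of the given measurements. This changes each answer law by at most $20\eta$. From now on, $K^x$ and $L^y$ denote the smoothed measurements, and $P^x$ and $Q^y$ denote their polynomial approximations. By Proposition 3(ii), the polynomials have $\|\cdot\|_{(2)}\le1$, and their influences are at most those of the smoothed measurements.

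Draw $s$ and $h$ as in Section 2.1. Independently, draw $\tau=\tau_0e^{-U}$ with $U$ uniform on $[0,\ell]$. Let

$$H_x=\{i:\operatorname{Inf}_i(K^x)>\tau\},\qquad H'_y=\{i:\operatorname{Inf}_i(L^y)>\tau\}.$$

Each of these sets has at most $k_0/2$ elements. Let $\hat K^x$ be the measurement that Theorem 2(ii) assigns to $\Theta_{H_x}P^x$. Let $\hat L^y$ be the one it assigns to $\Theta_{H'_y}Q^y$. Each depends only on its own question and on $(s,h,\tau)$.

We now fix $x$ and $y$ and drop these superscripts. Theorem 1 is always applied conditionally on τ.

**The rounding error.** By Lemma B.1(ii),

$$[P^*P-I]=[P^*P-K^*K]\le\|P-K\|_{(4)}\big(\|P\|_{(4)}+\|K\|_{(4)}\big)\le3\eta .$$

Theorem 2(ii) and (3) then give

$$N_4(\hat K-\Theta_{H_x}P)^4\le9\eta^2+3\eta^4\le(2\sqrt\eta)^4 .\tag{6}$$

**The disagreement between the players.** Put

$$H=H_x\cup H'_y,\qquad M=H'_y\setminus H_x,\qquad\tilde P=\mathcal E_MP,\qquad\tilde Q=\mathcal E_{H_x\setminus H'_y}Q .$$

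No component of $\tilde P$ meets $M$, so $\Theta_{H_x}\tilde P=\Theta_H\tilde P$. In the same way, $\Theta_{H'_y}\tilde Q=\Theta_H\tilde Q$.

Write $a_i=\operatorname{Inf}_i(K)$ and $b_i=\operatorname{Inf}_i(L)$. Site $i$ lies in $M$ exactly when $a_i\le\tau<b_i$. For $a_i>0$, this has probability at most $\ell^{-1}\log_+(b_i/a_i)$. Since $a\log_+(b/a)\le b$, Lemma B.1(i) gives

$$N_4(K-\mathcal E_MK)^4\le4\,\mathbb E\sum_{i\in M}a_i\le\frac4\ell\sum_ib_i\le\eta^4 .$$

Together with Lemma B.1(iii), this yields

$$N_4(K-\tilde P)\le2\eta,\qquad N_4(P-\tilde P)\le3\eta .\tag{7}$$

The column $P-\tilde P$ has norm $\|\cdot\|_{(2)}\le1$ and influences at most τ outside $H_x$. By (3),

$$N_4\big(\Theta_{H_x}(P-\tilde P)\big)^4\le(3\eta)^4+\eta^4\le(4\eta)^4 .$$

Combining this with (6), we obtain

$$N_4(\hat K-\Theta_H\tilde P)\le2\sqrt\eta+4\eta\le6\sqrt\eta .\tag{8}$$

By symmetry, (7) and (8) also hold for the second player.

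**Combining the bounds.** Theorem 2(i) with (7), then Theorem 1, and then Theorem 2(i) with (8) give

$$\begin{aligned}
\big|\mathsf p(K,L)-\mathbb E\,\mathsf p(\tilde P,\tilde Q)\big|_1&\le30\eta,\\
\big|\mathbb E\,\mathsf p(\tilde P,\tilde Q)-\mathbb E\,\mathsf p(\Theta_H\tilde P,\Theta_H\tilde Q)\big|_1&\le\eta^4,\\
\big|\mathbb E\,\mathsf p(\Theta_H\tilde P,\Theta_H\tilde Q)-\mathbb E\,\mathsf p(\hat K,\hat L)\big|_1&\le90\sqrt\eta .
\end{aligned}$$

Adding the smoothing error $20\eta$, the total is at most $141\sqrt\eta=\varepsilon$.

For the assertion about games, average over the questions, choose the best realisation of $(s,h,\tau)$, and take the supremum over $n$. ∎

## E Proofs of Lemma 5 and Corollary 7: Common bits

We use the structure theorem for fixed points of channels [5]. Let Λ be a unital completely positive map on a matrix algebra, and suppose it preserves an invertible state σ. Then the underlying space has a decomposition $\bigoplus_k\mathbb C^{d_k}\otimes\mathbb C^{e_k}$ with two properties. The fixed points of Λ are exactly $\bigoplus_kM_{d_k}\otimes I$, and σ has the form $\bigoplus_k\sigma_k\otimes\sigma_k'$.

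*Proof of Lemma 5.* Suppose $(\Pi,\Pi')$ is a common bit with probability $q$. Then

$$\operatorname{tr}\psi\big((\Pi-q)\otimes(\Pi'-q)\big)=q(1-q).$$

By Lemma B.1(i), both $[\Pi-q]^2$ and $[\Pi'-q]^2$ are at most $q(1-q)$. Hence $\rho=1$.

Conversely, suppose $\rho=1$. Define

$$\Lambda_1(B)=\sigma_A^{-1/2}\operatorname{tr}_B\big(\psi(I\otimes B)\big)\sigma_A^{-1/2},\qquad\Lambda_2(A)=\sigma_B^{-1/2}\operatorname{tr}_A\big(\psi(A\otimes I)\big)\sigma_B^{-1/2}.$$

Each map is unital, and each is the composition of a transpose with a completely positive map. So $\Lambda=\Lambda_2\Lambda_1$ is unital and completely positive, and it preserves $\sigma_B$. For the inner products that define $[\cdot]$,

$$\langle A,\Lambda_1B\rangle=\operatorname{tr}\psi(A^*\otimes B)=\langle\Lambda_2A,B\rangle .$$

Thus ρ is the norm of $\Lambda_1$ on the mean-zero operators. Since $\rho=1$, the map Λ has a fixed point that is not a scalar. By the structure theorem, Λ fixes a projection $\Pi'\ne0,I$ that commutes with $\sigma_B$.

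Put $\Pi=\Lambda_1(\Pi')$ and $q=\operatorname{tr}\sigma_B\Pi'\in(0,1)$. Then $0\le\Pi\le I$ and $\operatorname{tr}\sigma_A\Pi=q$. Moreover, $\operatorname{tr}\psi(\Pi\otimes\Pi')=[\Pi']^2=q$. It follows that

$$0\le\operatorname{tr}\psi\,(\Pi\otimes I-I\otimes\Pi')^2=\operatorname{tr}\sigma_A(\Pi^2-\Pi)\le0 .$$

Hence Π is a projection, and $(\Pi,\Pi')$ is a common bit. ∎

*Proof of Corollary 7.* Part (ii) is Theorem 6. For (i), suppose ψ has a common bit. This bit is not coherent, so ψ is a mixture of two states, supported on the ranges of $\Pi\otimes\Pi'$ and $(I-\Pi)\otimes(I-\Pi')$. A coherent common bit of either state would also be one for ψ. By induction on the dimension,

$$\psi=\sum_{k\le r}p_k\psi_k ,$$

where the $\psi_k$ have no common bits and live on orthogonal subspaces for each player. Both players can read the label $k$ without disturbing $\psi_k$.

Let $\tilde\psi=\bigotimes_k\psi_k$. The Hoeffding decomposition across the factors and Lemma 5 give $\rho(\tilde\psi)=\max_k\rho(\psi_k)<1$. Conditioning on the labels shows that $\omega_n(G,\psi)\le\omega_n(G,\tilde\psi)$.

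Let $D_0$ be given by Theorem 4 for $\tilde\psi$ with error $\varepsilon/2$. The expected number of copies of ψ needed to see each label $D_0$ times is at most $D_0\sum_kp_k^{-1}$. By Markov's inequality, $\lceil2\varepsilon^{-1}D_0\sum_kp_k^{-1}\rceil$ copies of ψ yield $\tilde\psi^{\otimes D_0}$ with probability at least $1-\varepsilon/2$. This proves (i). ∎

## F Proof of Theorem 6: Undecidability

Write $\omega^*(G)$ for the supremum of the winning probability over all finite-dimensional strategies. We use two published results.

- **MIP\* = RE [12].** There is a computable map from Turing machines $\mathcal M$ to games $G_{\mathcal M}$ with the following properties. If $\mathcal M$ does not halt, then $\omega^*(G_{\mathcal M})\le1/2$. If $\mathcal M$ halts, then $G_{\mathcal M}$ has a perfect finite-dimensional strategy that is projective and *consistent*. Consistency means that each measurement operator $A$ satisfies $(A\otimes I)\varphi=(I\otimes A)\varphi$ on the shared vector φ.
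- **Parallel repetition [6].** If $\omega^*(G)\le1/2$, then the $r$-fold repetition satisfies $\omega^*(G^r)\le C\,r^{-1/4}\log r\,\log 2t$ for $r\ge2$.

Consistent measurements commute with the reduced states of φ. By restricting to one eigenspace, we may therefore assume that the perfect strategy uses a maximally entangled state.

**Step 1: Extracting dephased pairs.** Let $(\Pi,\Pi')$ be a coherent common bit. Write $\Pi_1=\Pi$ and $\Pi_0=I-\Pi$, and define $\Pi'_1,\Pi'_0$ in the same way. The state ψ is supported on the range of $\Pi_0\otimes\Pi_0'+\Pi_1\otimes\Pi_1'$. By coherence, its off-diagonal block is nonzero. We can thus choose orthonormal bases $(e_{u,j})_j$ and $(f_{u,j})_j$ of the ranges of $\Pi_u$ and $\Pi'_u$ such that

$$c=\langle e_{0,1}\otimes f_{0,1}|\,\psi\,|e_{1,1}\otimes f_{1,1}\rangle\ne0 .$$

The first player applies the isometry

$$e_{u,1}\mapsto|u\rangle|{*}\rangle,\qquad e_{u,j}\mapsto|u\rangle|u,j\rangle\quad(j>1),$$

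and discards the second register. The second player does the same with the vectors $f_{u,j}$. They now share

$$p_0|00\rangle\langle00|+p_1|11\rangle\langle11|+c\,|00\rangle\langle11|+\bar c\,|11\rangle\langle00| ,\qquad p_0,p_1>0 .$$

They take two such pairs, and each measures the parity of their own two qubits. The outcomes agree, and they are odd with probability $2p_0p_1$. In that case, after relabelling, the players share the state $\psi_\beta$ of (4), with $\beta=|c|^2/(p_0p_1)>0$. Both players know when this has succeeded. They can therefore obtain any number of copies of $\psi_\beta$ with probability arbitrarily close to one.

**Step 2: Tiling the hypercube.** Take $N=2^k$ copies of $\psi_\beta$, indexed by $v\in\mathbb F_2^k$. Their joint state is

$$2^{-N}\sum_{z,z'\in\mathbb F_2^N}\beta^{\operatorname{dist}(z,z')}\,|z,z\rangle\langle z',z'| ,$$

where dist is the Hamming distance. Let $\mathcal C$ be the kernel of the map $z\mapsto\sum_vz_v\,v$, and let $\delta_v$ be the $v$-th unit vector. Every $z$ can be written uniquely as $z=g+\delta_v$ with $g\in\mathcal C$.

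Each player applies the bijection $z\mapsto(g,v)$ and discards $g$. Two distinct strings with the same $g$ are at distance two. The remaining state is therefore

$$\beta^2\,\Phi_N+(1-\beta^2)\,\frac1N\sum_v|v,v\rangle\langle v,v| ,$$

where $\Phi_N$ is maximally entangled in dimension $N$.

Now fix any dimension $N_0$. By measuring in blocks of size $N_0$, the players turn $\Phi_N$ into $\Phi_{N_0}$ with probability at least $1-N_0/N$. Letting $N\to\infty$, we conclude that $\omega(G,\psi)\ge\beta^2$ whenever $G$ has a perfect strategy on a maximally entangled state.

**Step 3: The reduction.** Fix a positive rational number below $\beta^2/4$. Given $\mathcal M$, compute an $r$ for which the repetition bound for $G_{\mathcal M}$ falls below this number, and let $G=G_{\mathcal M}^r$.

If $\mathcal M$ halts, then $G$ has a perfect strategy on a maximally entangled state, and so $\omega(G,\psi)\ge\beta^2$. If $\mathcal M$ does not halt, then $\omega(G,\psi)\le\omega^*(G)\le\beta^2/4$. An algorithm that separated these two cases would decide the halting problem. ∎
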